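# Local stability implies global stability for Nicholson's blowflies equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Smith's conjecture: the positive equilibrium of Nicholson's blowflies equation attracts all positive solutions whenever it is locally asymptotically stable. The same argument proves Wright's conjecture without computer assistance. We also disprove the conjecture of Liz, Tkachenko and Trofimchuk that a negative Schwarzian derivative suffices for this conclusion.

## 1. Introduction

Bernard and Crauste [BC] showed that, for a given mean delay, the discrete delay is the least stable delay distribution in a scalar linear feedback equation. Hayes' boundary [H] is therefore the decisive linear threshold. Their applications are nonlinear population models, for which this gives only local information. Even for a discrete delay, a long-standing question is whether oscillations can persist on the stable side of that boundary.

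The standard test case is

$$\dot N(t)=-\delta N(t)+\beta N(t-h)e^{-aN(t-h)},\qquad \beta>\delta>0,\quad a,h>0.\tag{1}$$

Put $b=\ln(\beta/\delta)-1$ and $N^*=(1+b)/a$. Smith [S, p. 116] conjectured in 1995 that local and global asymptotic stability of $N^*$ are equivalent.

**Previous results.** The best global criterion I know is due to Liz, Tkachenko and Trofimchuk [LTT, Theorem 2.1]. It says that $N^*$ is globally stable if $b\le1$, or if

$$e^{-\delta h}>b\ln\frac{b^2+b}{b^2+1}.\tag{2}$$

For every $b>1$ this stops short of Hayes' boundary. Balázs and Röst [BR] proved that the Hopf bifurcations of (1) are supercritical.

The limit $b\to\infty$ is Wright's equation $\dot x=e^{-x(t-\tau)}-1$. Wright [W] proved global stability for $\tau\le3/2$. His conjectured range $\tau\le\pi/2$ was established by the computer-assisted proofs in [BCKN, BJ]. For Wright-type equations with monotone feedback and negative Schwarzian, the constant $37/24$ was obtained in [DHKT].

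**Theorem 1 (Smith's conjecture).** *The equilibrium $N^*$ is globally asymptotically stable among positive solutions if and only if $b\le1$, or $b>1$ and*

$$\delta h\le\frac{\arccos(-1/b)}{\sqrt{b^2-1}}.$$

Conjecture 2.1 of [LTT] asserts that local stability implies global stability for a general class of negative feedbacks with nonpositive Schwarzian. That conjecture is false.

**Theorem 2.** *For each $c\in[7/8,1)$ there are $\tau>0$ and a bounded analytic $f$, with $f(0)=0$, $f'>0$ and strictly negative Schwarzian, such that*

$$\dot x=-cx-f(x(t-\tau))\tag{3}$$

*has both an exponentially stable zero solution and a nonconstant periodic solution.*

The main new tool for Theorem 1 is inequality (16). It compares the Fourier coefficients of a periodic solution with those of its feedback, using a test function that exactly cancels the leading cubic interaction. Sections 3–6 supply the coarse bounds needed to apply it. The amplitude estimates follow the method of [W, LTT], and the use of $\int\dot x\,\varphi(x)=0$ comes from Popov's criterion.

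The numerical steps are evaluations of elementary functions and one-variable polynomial inequalities, which can be checked with a calculator.

## 2. Setting

Assume $b>1$. Put $c=1/b$ and $x=aN-1-b$, and multiply time by $\delta b$. Then (1) becomes (3), with

$$f(x)=n-(n+cx)e^{-x},\qquad n=1+c,\qquad\kappa=1-c.$$

We allow $0\le c<1$, so Wright's equation is included. Formulas at $c=0$ are limits. We write $f_c$ when the parameter matters. Set

$$s=\sqrt{1-c^2},\qquad\theta_*=\arccos(-c),\qquad\tau_*=\theta_*/s,$$

$$g(\xi)=-f(-\xi),\qquad w=x-f,\qquad z=\frac{cx+f}{n}=\Big(1+\frac{cx}n\Big)(1-e^{-x}).$$

Primes on these functions denote derivatives in their argument, and dots denote time derivatives. The function $\tau_*(c)$ has positive Taylor coefficients, so it is increasing and convex, and $\tau_*\ge\pi/2+c$.

We use the following known facts.

1. Solutions with $x>-n/c$ have compact limit sets in that region [W, LTT].
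2. Zero is locally asymptotically stable for $\tau\le\tau_*$ and unstable for $\tau>\tau_*$. Away from equality this is [H]. At equality the first Lyapunov coefficient is negative [BR, CM].
3. If $f'>0$ on the range of a compact limit set containing no equilibrium, that set is a periodic orbit. The periodic solution has one maximum and one minimum per minimal period and is strictly monotone between them [MS].

It therefore suffices, for $\tau\le\tau_*$, to prove that $f'>0$ on limit sets and that there is no nonconstant periodic solution.

By [LTT, W] we may assume that (2) fails, and that $\tau\ge3/2$ when $c=0$. Since $\ln(1+u)\le u/\sqrt{1+u}$, this gives

$$e^{-c\tau}\le\frac{\kappa}{\sqrt{n(1+c^2)}}=\frac{\kappa^{3/2}}{\sqrt{1-c^4}},\qquad\tau\ge\frac32+\frac{3c}4.\tag{4}$$

We use four ranges of $c$:

$$\mathrm I=[0,.2],\qquad\mathrm{II}=[.2,.5],\qquad\mathrm{III}=[.5,.6],\qquad\mathrm{IV}=[.6,1).$$

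With $t=c/\kappa$ we have the comparison principle

$$f'(\xi/\kappa)=e^{-\xi}(1+t\xi)e^{-t\xi}\quad\text{is nonincreasing in }c.\tag{5}$$

## 3. Amplitude bounds

Put $\ell(u)=(1-e^{-cu})/c$, $L_*=\ell(\tau_*)$ and $E_*=e^{-c\tau_*}$.

**Lemma 3.** *$L_*$ decreases in $c$, and $L_*\le1.58-.28c$ for $c\le.5$.*

*Proof.* With $u=c\tau_*$ we have $du/dc=(\tau_*+c)/s^2$, so
$$c^2\,dL_*/dc=e^{-u}(1+u)/s^2-1.$$
The first term equals $1$ at $c=0$. Its logarithmic derivative is negative because $\tau_*(\tau_*-c)>2$.

For $c\le.5$, the bounds $\arcsin c\le c+.19c^3$ and $s\ge1-.536c^2$ give $1/\tau_*\ge.6366-.41c-.085c^2$. Hence
$$\frac1{L_*}=\frac c2\Big(1+\coth\frac u2\Big)\ge\frac1{\tau_*}+\frac c2+.08c^2\tau_*\ge.6366+.09c+.04c^2+.08c^3.$$
The product of the last polynomial with $1.58-.28c$ exceeds $1$ on $[0,.5]$. ∎

Consider a compact invariant set other than $\{0\}$ in $x>-n/c$. Let $M$ and $-m$ be the largest and smallest values of its solutions.

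**Lemma 4.** *Let $L_*\le L<1/c$, $E=1-cL$ and $B=E-nE^2/2$.*

*(a) There is $x_*\ge0$ with $f(x_*)=cm$ and $m\le Lf(M)-Ex_*$.*

*(b) If $K\ge1$ and $g(\xi)\le\min(Y,K\xi)$ on $[0,m]$, then $M\le Y(L-B/K)$.*

*(c) If $f(\xi)\le Y[1-(1-\xi/(2Y))_+^2]$ on $[0,M]$, then $m\le A(l)Y$ for $0<l\le L$, where*
$$A(l)=L-2E+\frac{(1+2c)El}3+\frac{4E^2}{3l}\Big(1-\frac{cl}2+\frac{c^2l^2}{10}\Big).$$

*Proof.* Let the minimum occur at time $0$, and put $x_*=x(-\tau)$. Then $f(x_*)=cm$. For $-m\le x<0$ we have $z(x)<0$, hence $f(x)<cm$. So $x_*\ge0$, and $f\le f(M)$ on $[-m,M]$.

For $Y\ge f(M)$, integrating $\dot x\ge-cx-Y$ backwards gives $e^{-cu}x(-\tau-u)\le x_*+Y\ell(u)$. Variation of constants, with $v=\ell(u)$, yields
$$m\le-Ex_*+\int_0^L\min\Big\{f(M),\,f\Big(\frac{x_*+Yv}{1-cv}\Big)\Big\}\,dv.$$
This proves (a).

For (c), bound the integrand at argument $\xi$ by $Y(1-j)^2+j\xi$, which is valid for every $j\ge0$. Take $j=(1-cv)(2E/l)(1-v/l)_+$. The terms containing $x_*$ cancel, and the rest integrates to $A(l)Y$.

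At a maximum the same argument applies with $x_*=-x(-\tau)\ge0$ and integrand $\min(Y,K\xi)$. Bound this by $cvY+(1-cv)K\xi$ for $v\le E/K$, and by $Y$ afterwards. Again $x_*$ cancels, and (b) follows. ∎

To apply (c), suppose $f\le F$ on $[0,\infty)$, where $F$ increases and $(\xi-F(\xi))/\xi^2$ decreases. Take $u\ge M$ and $q=F(u)/u$. The hypothesis of (c) then holds with

$$Y=F(u)\ \text{ if }q\le\tfrac12,\qquad Y=\frac{F(u)}{4q(1-q)}\ \text{ otherwise}.\tag{6}$$

We may take $F=(1-e^{-\kappa\xi})/\kappa$ by (5). For $c\le.5$ we may also take $F=f$, because $w'''\le0$ on $[0,\infty)$.

Set $\nu=\kappa/n$ and $\Psi(x)=\int_0^x w'(\xi)^2d\xi$. Define $\mu,\varepsilon,r,S$ by this table.

| Range | $M\le$ | $f(x)/x\in$ | $\mu$ | $\varepsilon$ | $r$ | $S$ |
|---|---|---|---|---|---|---|
| I | $1.45/\kappa$ | $[.52,1.5]$ | $.358$ | $1.05+c$ | $1.15$ | $4.315+c$ |
| II | $2.6$ | $[.4124,1.57]$ | $.461$ | $4/3$ | $1.05,\ .95,\ .79$ | $4.17$ |
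| III | $2.84$ | $[.468,4/3]$ | $.395$ | $8/7$ | $3.2\kappa/n^2$ | $1/c+8/7$ |
| IV | $2.04$ | $[.6,4/3]$ | unused | $8/7$ | $3.2\kappa/n^2$ | $1/c+8/7$ |

The three values of $r$ in II refer to $[.2,.3]$, $[.3,.4]$ and $[.4,.5]$.

**Proposition 5.** *The tabulated bounds hold. On $[-m,M]$ we also have*
$$f'>0,\qquad \nu z\ge-r,\qquad U:=1/z'+\varepsilon-1\le S,$$
*and $\Psi(x)/x\le\mu$ in I–III. The number $\lambda=\sup|w/x|$ satisfies $\lambda\le2.5\kappa$ and $\lambda^2\le\kappa$. Finally,*
$$\alpha:=\frac{2\nu}\pi\big(z(M)-z(-m)\big)\le\begin{cases}1.24&\text{in I and II},\\4r/\pi&\text{in III and IV}.\end{cases}$$

*Proof.* In I and II take $L=1.58-.28c$. Expansion gives $B\ge.5-.56c$. It also shows that $A(3/2)$ is convex in $c$ on I, and $A(4/3)$ on II. Their endpoint values give
$$A(3/2)\le.99\ \text{ on I},\qquad A(4/3)\le\bar A:=.858+.654c\ \text{ on II}.$$

*Range I.* Suppose $\kappa M\ge1.45$, and put $y=1-e^{-\kappa M}$. Lemma 4(c) and (6) give $\kappa m\le u:=.995y$. Apply Lemma 4(b) with $\kappa Y=e^u-1$ and $K=(e^u-1)/u<2$. We obtain
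$$-\ln(1-y)\le1.524(e^u-1)-.388u.$$
The Taylor coefficients in $y$ of the left side minus the right side change sign once, from negative to positive. At $y=1-e^{-1.45}$ the right side is below $1.445$. The inequality therefore fails there and for all larger $y$.

Thus $\kappa M\le1.45$, and Lemma 4(c) gives $\kappa m\le.762$. By (5), $\kappa g(m)\le1.143$.

*Range II.* Suppose $M\ge2.6$. Then $f(M)\le M/2$, so $m\le\bar Af(M)$ and $\kappa m\le\kappa n\bar A\le.96$. By (5) we may use $K=1.68$, and Lemma 4(b) gives
$$M\le\Phi(M):=1.31\,g(\bar Af(M)).$$
Here $Mf'(M)/f(M)\le.42$. Also $\xi g'/g\le\xi/(1-e^{-\xi})\le2.15$ for $\xi\le n\bar A<1.78$. Hence $\Phi(M)/M$ decreases for $M\ge2.6$.

We have $\bar Af(2.6)\le.747+1.57c$. The bound $g(.747+1.57c)<1.984$ is equivalent to
$$(1+.253c-1.57c^2)e^{.747+1.57c}<2.984+c.$$
Both logarithms are concave. The tangent to the left logarithm at $c=.42$ lies below the right logarithm at both endpoints: $1.157<1.158$ and $1.243<1.248$. So the bound holds, and $\Phi(2.6)<2.6$, a contradiction.

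Consequently $M\le2.6$, $m\le.747+1.57c$ and $\kappa m\le.855$. Comparison with $c=.2$ in (5) gives $\kappa g(m)\le\min(1.338,1.984\kappa)$.

*The other bounds in I and II.* Since $m<1.54$, we have $f'\ge1$ on $[-m,0]$. The bounds on $f/x$, $\nu z$ and $U$ follow by evaluation at the endpoints, using (5) and
$$-\nu z(-m)=(c\kappa m+\kappa g(m))/n^2.$$
In particular, $z'\ge.2345$ and $\nu z(M)\le.77$ in I, while $z'\ge.2607$ and $\nu z(M)\le.885$ in II.

For $x>0$ the function $w'$ is nonnegative and concave. Favard's inequality gives $\Psi/x\le\frac43(w/x)^2\le\mu$. For $x<0$, (5) bounds $\Psi/x$ in I and II respectively by
$$\frac1{.762}\int_0^{.762}(e^\xi-1)^2d\xi<.358,\qquad
\frac1{1.069}\int_0^{1.069}\big((1-.2\xi)e^\xi-1\big)^2d\xi<.457.$$

*Ranges III and IV.* Put $G(c)=\max g=ce^{1/c}-n$. Both $G$ and $cG$ decrease. The function
$$g(\xi)/\xi=\sum_{j\ge0}\frac{(1-jc)\xi^j}{(j+1)!}$$
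is concave and at most $\min(1+\kappa\xi/2,\ 1+\xi/4-\xi^3/48)\le4/3$.

At $c=.5,.6,.7$, upper bounds for $L_*$ are $1.4032,1.3501,1.2854$. Take $L=L_*$. Then $B\ge.161$ on $[.5,.6]$ and $B\ge.091$ on $[.6,.7]$. Lemmas 3 and 4 give
$$M\le\min(1.29,L_*)\,G(c).\tag{7}$$

We next prove $cm<1$, which is equivalent to $f'>0$. Suppose $cm\ge1$ and $c\le.8$. Then $x_*\ge1.25$, because $f_{.8}(1.25)<1$. For $c\in[c_1,c_2]$ put $V=\min(1.29,L_*(c_1))c_1G(c_1)$. Since $cf_c(V/c)$ increases in $c$ and $cE_*$ decreases, Lemma 4(a) implies
$$1\le\frac{L_*(c_1)\,c_2f_{c_2}(V/c_2)}{1+1.25c_2E_*(c_2)}.$$
On the five intervals with endpoints $.5,.6,.65,.7,.75,.8$, the right side is below $.970,.953,.979,.993,.979$. This is a contradiction.

For $c\ge.8$ use $cm\le f_c(G(c)/c)$. On $[.8,.82]$, $[.82,.9]$ and $[.9,1)$ this is at most
$$f_{.82}(1.2404)<.9994,\qquad f_{.9}(1.167)<.982,\qquad G(.9)/.9<.93.$$

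Concavity and (7) now give the bounds on $f/x$. The bounds involving $U$, $r$ and $\alpha$ follow from
$$z'\ge c/n,\qquad n|z(-m)|\le1+G\le3.2,\qquad nz(M)\le n+cM\le3.2.$$

In III, comparison with $c=.5$ and Favard's inequality give $\Psi/x\le.378$ for $x>0$. For $x<0$ we have $-.36\le w'\le1$, so $w'^2\le.64w'+.36$. Since $f/x\ge.946$ there, $\Psi/x\le.395$.

The claims about $\lambda$ follow from the table except in IV. There $cM\le g(m)$ and $cm\le f(M)$. These give $g(m)/m\ge c^2$ and, using $g(\xi)/\xi\le n/(2c)$,
$$f(M)/M\ge2c^3/n\ge1-2.5\kappa.$$
Hence $\lambda\le\min(.4,2.5\kappa)$, which proves both claims. ∎

## 4. A pointwise inequality

For Wright's equation, $z'=1-z$ exactly. The following inequality replaces this identity.

**Lemma 6.** *On $[-m,M]$ we have $U(\varepsilon-\nu z)\ge\varepsilon^2$.*

*Proof.* Put $y=1-e^{-x}$, $u=x-y$, $v=1-(1+x)e^{-x}$ and $\eta=1-1/\varepsilon$. Then
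$$w'=\kappa y+cv,\qquad w'-\kappa z=\frac cn(2cv-\kappa u).$$
The claim is therefore equivalent to
$$c(\kappa u-2cv)\le\eta\kappa zw'.\tag{8}$$

Let $x<0$. If $w'\ge0$, then $U\ge\varepsilon$ and the claim is immediate. Otherwise $zw'>0$. Since $u\le v$ and $u\le y^2/2$, the left side of (8) is at most $c(1-3c)_+y^2/2$. This settles $c\ge1/3$.

For $c\le1/3$ we have $m\le1.271$, so $z/y\ge.68$ and $\kappa w'/y\ge\kappa(1-1.77c)\ge1-3c$. Now (8) follows from $.68\eta\ge c/2$.

Let $x>0$, and put $t=c/\kappa$ and $l=c/n=t/(1+2t)$. We have $xv/y\ge u$, since $x\le2\sinh(x/2)$. It therefore suffices to prove
$$t(u-2tv)/y^2\le\eta\,(1+lx+tv/y+ltu).\tag{9}$$
Write the two sides as $\sum A_jy^j$ and $\eta\sum B_jy^j$. Then
$$A_j=\frac t{j+2}\Big(1-\frac{2t}{j+1}\Big),\quad B_0=1,\quad B_1=l+\frac t2,\quad B_j=\frac1j\Big(l+lt+\frac t{j+1}\Big)\ \ (j\ge2).$$
We have $A_0<\eta$, and $(j+2)A_j$ increases. The sequence $(j+2)B_j$ decreases for $j\ge2$, and also from $j=1$ when $t\le1$. When $t\ge1$, we have $A_1\le0$.

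Thus $A_j-\eta B_j$ changes sign at most once, from negative to positive. It suffices to check (9) at one point $x\ge M$.

- In I take $x=1.82$. Since $\eta\ge.047+.61t$, the claim follows from $t(1.4-1.54t)\le(.047+.61t)(1+1.86t)$.
- In II take $x=2.6$. After multiplication by $4(1+2t)$, it follows from $1-2.425t-5.54t^2+13.672t^3>0$ for $t\ge0$.
- In III and IV take $x=2.84$. Here $t\ge1$, the left side is below $.393$, and the right side exceeds $.425$. ∎

## 5. The period

Suppose that $x$ is a nonconstant periodic solution with minimal period $T$. Put $\omega=2\pi/T$ and $\theta=\omega\tau$. For a frequency $\Omega$, define
$$D=c-(c+i\Omega)e^{i\Omega\tau}=P-iQ,\qquad\Delta=n-D,\qquad H=n/D.$$
Direct calculation gives
$$P=c(1-\cos\Omega\tau)+\Omega\sin\Omega\tau,\qquad|D|^2=\Omega^2+2cP,\qquad|\Delta|^2=\Omega^2+n^2-2P.$$
A subscript $k$ means evaluation at $\Omega=k\omega$. By (3), $z(x(t))$ has mean zero, and
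$$\hat w_k=\Delta_k\hat x_k,\qquad \hat x_k=H_k\hat z_k\quad(k\ne0).$$
The first identity also holds for $k=0$, with $\Delta_0=n$.

We claim that
$$|\Delta(\Omega)|>\lambda\quad\text{if }\Omega\tau\ge\pi.\tag{10}$$
Indeed, $\kappa\tau_*^2\le\pi^2/2$. If $\Omega\tau\le2\pi$, then $P\le2c$, so $|\Delta|^2\ge\Omega^2+\kappa^2>2\kappa$. Otherwise $c^2+\Omega^2>1+6\kappa\ge(1+\lambda)^2$.

Since $|w|\le\lambda|x|$, Parseval's identity and (10) force $T>2\tau$.

By fact 3, each period consists of one positive and one negative excursion. One of them is longer than $\tau$. So is the next, because $e^{ct}|x|$ increases during its first $\tau$ units of time. Each excursion reaches its extremum within time $\tau$.

**Lemma 7.** *We have $T\le4\tau+v$, where $v=1.71-4.4c$ in I, $v=1.89-3.44c$ in II, and $v=0$ in III and IV.*

*Proof.* Consider an excursion on which $f(x)/x\ge q$. We write the argument for a positive one. Let $d$ be the time from the preceding extremum to its start. Put
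$$a=e^{-c\tau}/q,\qquad J=\frac1c\Big(1-\frac{c\tau}{e^{c\tau}-1}\Big),\qquad V=1.2(a-J)_+.$$
We show that, if $V<\tau$, its length is at most $2\tau+(\tau-d)_++V$.

Place time zero $(\tau-d)_+$ after its start. Suppose $x>0$ on $(0,2\tau+y]$, where $V<y\le\tau$, and put $X=x(\tau)$. The function $\dot x+cx$ decreases on $[0,\min(d,\tau)]$, and afterwards $x$ decreases. Hence
$$x(u)\ge X\ell(u)/\ell(\tau)\qquad(0\le u\le\tau).$$

Set $I(u)=\int_0^ue^{ct}f(x(t))\,dt$. Then $e^{cu}x(\tau+u)=X-I(u)$. Positivity at $2\tau+y$ gives
$$a\big(X-I(\tau)\big)\ge\int_0^y(X-I(u))\,du.$$
In particular $y\le a$. Rearranging and inserting the lower bound for $x$, we get
$$(a-y)X\ge\int_0^\tau\big(a-(y-u)_+\big)\,dI(u)\ge X\Big(J-\frac{y^3}{6a\tau}\Big).$$
Here we used $e^{cu}\ell(u)/\ell(\tau)\le e^{c\tau}u/\tau$. Since $y^2\le a\tau$, it follows that $y\le V$, a contradiction.

Write $V_\pm$ for the two values of $V$. If either excursion has $d\le\tau$, its predecessor has length at most $\tau+d$. Otherwise, add the two length bounds. In both cases $T\le4\tau+V_++V_-$.

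By (4), $J\ge3/4$. In I this gives $V_+\le1.409-2.97c$ and $V_-\le.3-1.5c$.

In II we have $V_-=0$, and for the positive excursion
$$a\le2.6e^{-1.65c}/(.9257+.7326c).$$
This bound is convex in $c$, and its endpoint values give $V_+\le1.89-3.44c$.

For $c\ge.5$, (4) gives $c\tau\ge1$ and $ca\le.391<.418\le cJ$, so $V_\pm=0$. ∎

In particular, $\omega\ge.778$ in I, $\omega\ge.638$ in II and $\omega\ge.567$ in III. Also $\omega\ge.7$ for $c\le.3$, and always $\theta\ge1.222$.

We need two bounds for higher harmonics. The factorization
$$P=2\sin\tfrac{\Omega\tau}2\,\big(c\sin\tfrac{\Omega\tau}2+\Omega\cos\tfrac{\Omega\tau}2\big)$$
and the preceding estimates show that, in I–III,
$$P_k\le0\qquad(k\ge3,\ k\theta\le2\pi).\tag{11}$$
For $u\ge2\pi$ we have $\sin u/u\le.1284$ and $(1-\cos u)/u^2\le.0236$. Thus, in all ranges,
$$P\le\sigma\Omega^2\quad(\Omega\tau\ge2\pi),\qquad\sigma:=\tau_*(.1284+.0236c\tau_*).\tag{12}$$

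## 6. The first two harmonics

Write $\Delta_1=1-Re^{-i\gamma}$, where $R=|c+i\omega|$ and $\gamma=\pi-\theta-\arg(c+i\omega)$. Then
$$Q_1=R\sin\gamma,\qquad P_2=2\sin\theta\,(2Q_1-c\sin\theta).$$

If $R<1$, then $\omega<s$. The assumption $\tau\le\tau_*$ and concavity of $\arg(c+i\omega)$ give $\gamma\ge(s-\omega)(\tau_*+c)$. Also $1-R\le s(s-\omega)$. By concavity in $c$, we have $\theta_*+cs\ge\pi n/2$. Therefore
$$R<1\quad\Longrightarrow\quad0<1-R\le\frac2\pi\kappa\gamma.\tag{13}$$

**Lemma 8.** *In I and II we have $-.155\le\gamma\le.17$, and*
$$4\operatorname{Re}H_2\le.652-1.69c\ \text{ in I},\qquad4\operatorname{Re}H_2\le.378\ \text{ in II}.$$
*In III we have $P_2\le.186n$, and in IV we have $P_2\le n/3$. In all ranges $\gamma\le1$.*

*Proof.* In IV, (10) applies to every $k\ge2$, so $|\Delta_1|\le\lambda\le.4$. The claims follow from $P_2\le2Q_1^2/c$, $\sin\gamma\le|\Delta_1|$ and $\gamma<\pi/2$.

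For I–III, rescale time so that the period is $2\pi$. Write $\langle\cdot\rangle$ for the mean and $X_k=2|\hat x_k|^2$. Integration by parts gives
$$\langle\dot w^2\rangle=-\langle\Psi(x)\ddot x\rangle\le\frac\mu4\langle(x-\ddot x)^2\rangle.$$
Since $n\hat x_0=\hat w_0$ and $|w|\le n|x|/2$, we have $\hat x_0^2\le\frac13\sum_{k\ge1}X_k$. Put
$$d_k=|\Delta_k|,\qquad\mu_k=\mu\Big(\frac{(1+k^2)^2}4+\frac1{12}\Big).$$
The preceding inequality and $\langle w\dot x\rangle=0$ become
$$\sum_{k\ge1}(k^2d_k^2-\mu_k)X_k\le0,\qquad\sum_{k\ge1}kQ_kX_k=0.$$
Since $|Q_k|\le d_k$, for any $\Lambda>0$ we obtain
$$k^2d_k^2-\mu_k\ge\Lambda kd_k\ \text{ for all }k\ge2
\quad\Longrightarrow\quad d_1^2+\Lambda|Q_1|\le\mu_1.\tag{14}$$

For $k\ge3$ the hypothesis holds with $\Lambda=3.1$ in I and II, and with $\Lambda=1.36$ in III. For $k\ge5$, use $d_k\ge k\omega-1\ge(\omega-.2)k$. For $k=3,4$, (11) and (12) give
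$$d_k^2\ge n^2+\min\{9\omega^2,\ (1-2\sigma)4\pi^2/\tau_*^2\}.$$
This yields $d_k\ge1.9$ in I and II (split at $c=.41$), and $d_k\ge1.61$ in III. These bounds suffice.

Lemma 7 gives $P_2\le2c+\omega^2v$, hence $d_2^2\ge\kappa^2+\omega^2(4-2v)$.

In III this yields $d_2\ge1.202$, so (14) applies with $\Lambda=1.36$. We get $|Q_1|\le.264$ and $d_1\le.655$, which prove the claims.

In I and II it yields $d_2\ge1.16$. For any lower bound $d$ of $d_2$ used below, we may take
$$\Lambda(d)=\min\{3.1,\ 2d-\mu_2/(2d)\}.$$
Suppose first that $\gamma\ge0$. Lemma 7 gives $\gamma\le1.02$. By (13), $R\ge R_0$, where $R_0=1-.637\gamma$ in I and $R_0=1-.51\gamma$ in II. So (14) implies
$$\sin^2\gamma+\Lambda R_0\sin\gamma\le\mu_1.\tag{15}$$
Here $\mu_1<.388$ in I and $\mu_1<.5$ in II. Taking $d=1.16$ excludes $\gamma\ge.33$ in I and $\gamma\ge.43$ in II.

For smaller $\gamma$, use the exact formula
$$d_2^2=1+4R^2-3c^2+2c(3-2c^2/R^2)\cos2\gamma-4(\omega^3/R^2)\sin2\gamma.$$
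As $R\ge.78$, it gives
$$d_2^2\ge|2R-ie^{-2i\gamma}|^2+c\big[(6-6.6c^2)\cos2\gamma-3c\big].$$
The modulus is at least $\sqrt5-2(1-R_0)-2\gamma$. The last term is nonnegative in I. In II it is at least $1.2\cos2\gamma-.18$, by concavity in $c$. We may therefore take
$$d=2.236-3.274\gamma\quad\text{in I},$$
$$d=.87(2.236-3.02\gamma)+.49\sqrt{1.2\cos2\gamma-.18}\quad\text{in II}.$$

With these choices, the left side of (15) is at least $R_0\sin\gamma\,(\Lambda(d)+\sin\gamma)$. This is a product of positive concave functions, so its minimum on an interval is at an endpoint. In I it exceeds $.403$ at $\gamma=.15$ and $.33$. In II it exceeds $.504$ at $\gamma=.17$ and $.43$.

Hence $\gamma<.15$ in I and $\gamma<.17$ in II. We can now use $\Lambda=2.83$ and $\Lambda=3.1$, respectively. These values also work when $\gamma<0$, because then $R\ge1$, $P_2<0$ and $d_2^2\ge5$. Thus
$$|Q_1|\le.132\ \text{ in I},\qquad|Q_1|\le.154\ \text{ in II},$$
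and in particular $\gamma\ge-.155$.

If $P_2\le0$, the bounds on $\operatorname{Re}H_2$ are immediate. Otherwise $\cot\theta>-c/(2\omega)$ and $\theta\ge\pi/2-\gamma$. Together with (13), these give $\sin\theta\ge.95$, so $P_2\le4Q_1-1.9c$. In particular $c\le.325$. Then (13) gives $\omega^2\ge.81$ in I and $\omega^2\ge.75$ in II. Finish with $4\operatorname{Re}H_2\le nP_2/\omega^2$. ∎

## 7. Proof of Theorem 1

### The main inequality

Keep the period normalized to $2\pi$. We have $U\dot z=\dot x+(\varepsilon-1)\dot z$. For any function $\phi$, expand $(U\dot z-\varepsilon\phi)^2/U$ and use Lemma 6 and $U\le S$. This gives
$$(\dot x-\dot z)\dot z+\varepsilon(\dot z-\phi)^2-\nu z\phi^2\ \ge\ \frac1S\big(\dot x-\dot z+\varepsilon(\dot z-\phi)\big)^2.$$

Write $z=\sum_{k\ge1}a_k\cos(kt+\varphi_k)$ with $a_k\ge0$ and $\varphi_1=0$. Note that $\nu a_1\le\alpha$. Choose
$$\phi=-a_1\sin t+\chi,\qquad\chi=-\sum_{k\ge2}b_ka_k\sin(kt+\varphi_k),$$
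with real $b_k=O(k)$. Orthogonality gives
$$\langle z\phi^2\rangle=\langle z\chi^2\rangle+\frac{2b_2-1}4a_1^2a_2\cos\varphi_2+\frac{a_1}2\sum_{k\ge2}(b_{k+1}-b_k)a_ka_{k+1}\cos(\varphi_{k+1}-\varphi_k).$$

We set $b_2=1/2$. This removes the only term that is linear in the higher harmonics.

Average the pointwise inequality and use $\nu z\ge-r$. Add a multiple $p$ of the identity $\sum k\operatorname{Im}H_k\,a_k^2=0$, which follows from $\langle z\dot x\rangle=0$. We obtain

$$\boxed{\ \sum_{k\ge1}F_ka_k^2\le\sum_{k\ge2}\alpha_ka_ka_{k+1},\qquad\alpha_k=\alpha|b_{k+1}-b_k|.\ }\tag{16}$$

Here $F_1=1-\operatorname{Re}H_1+p\operatorname{Im}H_1$, and for $k\ge2$,
$$F_k=k^2(1-\operatorname{Re}H_k)+pk\operatorname{Im}H_k-\varepsilon(k-b_k)^2-rb_k^2+\frac{|k(H_k-1)+\varepsilon(k-b_k)|^2}S.$$
Completing the square in $\operatorname{Im}H_k$ gives
$$F_k\ge k^2(1-\operatorname{Re}H_k)-\varepsilon(k-b_k)^2-rb_k^2-p^2S/4.\tag{17}$$

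### The first harmonic

Take $p=0$ if $R\ge1$, and $p=2\kappa/\pi$ otherwise. We have
$$|D_1|^2F_1=(R-1)(R+c)+\kappa R(1-\cos\gamma)+pnR\sin\gamma.$$
This is nonnegative if $R\ge1$. If $R<1$, then $R\ge1/2$, and (13) gives $1+c/R\le n+\gamma/\pi$. By (13) again, it suffices that
$$\frac2\pi\Big(\frac{n\gamma^3}6+\frac{\gamma^2}\pi\Big)\le1-\cos\gamma,$$
which holds for $0\le\gamma\le1$. Hence $F_1\ge0$ for every $\tau\le\tau_*$.

It remains to show that
$$\mathcal Q=\sum_{k\ge2}\big(F_ka_k^2-\alpha_ka_ka_{k+1}\big)$$
is positive unless all $a_k$ with $k\ge2$ vanish. Except where stated, take $b_k=\varepsilon k/(\varepsilon+r)$ for $k\ge3$.

In the tail we use $2a_ka_{k+1}\le a_k^2+a_{k+1}^2$. We then complete squares downwards: if the remaining coefficient at $k+1$ is at least $e>0$, the cost at $k$ is at most $\alpha_k^2/(4e)$.

### Ranges I and II

For $k\ge3$, (11) and (12) give $\operatorname{Re}H_k\le n\sigma/(1+2c\sigma)$. The resulting bounds are:

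| $c$ | $[0,.2]$ | $[.2,.3]$ | $[.3,.4]$ | $[.4,.5]$ |
|---|---|---|---|---|
| $\operatorname{Re}H_k\le$ | $.271$ | $.312$ | $.359$ | $.413$ |
| $\varepsilon r/(\varepsilon+r)\le$ | $.599$ | $.588$ | $.555$ | $.497$ |

Also $p^2S/4\le.438\kappa$ in I and $p^2S/4\le.271$ in II. Hence, for $k\ge4$,
$$F_k\ge.086k^2-.271,\qquad\alpha_k\le.78.$$
The tail leaves a coefficient at least $1.48$ at $k=5$, and therefore at least $1$ at $k=4$.

*Case $\theta\le2\pi/3$.* Here take $b_3=1$. By (11) and (17), $F_3\ge2.34$. Since $\alpha_3\le1.875$, at least $1.46$ remains at $k=3$. Since $\alpha_2\le.62$, the cost at $k=2$ is below $.066$.

Lemma 8 and (17) give $F_2\ge.23$ in I. In II they give
$$F_2\ge1-.2625-.271-.378>.088.$$
So $\mathcal Q$ is positive.

*Case $\theta>2\pi/3$.* Then $\omega>s$, $p=0$ and $P_2<0$. Lemma 8 gives $\theta\le\theta_*+.155$, so we are in II and $F_2\ge.7375$.

Also $2\pi<3\theta\le2\pi+.465$. Hence $P_3\le.188(3\omega)^2$ and $\operatorname{Re}H_3\le.24$, which gives $F_3\ge1.548$. As $\alpha_3\le.78$, at least $1.39$ remains at $k=3$. As $\alpha_2\le1.72$, the cost at $k=2$ is below $.54$. Again $\mathcal Q$ is positive.

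### Ranges III and IV

We first show that $1-\operatorname{Re}H_k\ge1.14\kappa$ for $k\ge3$. Since
$$1-\operatorname{Re}H=\frac{\Omega^2-\kappa P}{\Omega^2+2cP},$$
this is equivalent to $\kappa P/\Omega^2\le(1-1.14\kappa)/(1+2.28c)$.

On $[.5,.6]$, $[.6,.7]$ and $[.7,1)$, the right side is at least $.200,.229,.253$. The function $\kappa\tau_*$ decreases, and $c\kappa\tau_*^2$ increases to $\pi^2/2$. So for $\Omega\tau\ge2\pi$, (12) bounds the left side by $.199,.196,.244$. For $3\pi/2\le\Omega\tau\le2\pi$, the bound $P\le c$ gives $.083,.103,.223$. This proves the claim.

Next, $\varepsilon r/(\varepsilon+r)\le.877\kappa$ and $p^2S/4\le.16\kappa$. Using $\alpha\le4r/\pi$, we get
$$F_k\ge(.263k^2-.16)\kappa,\qquad\alpha_k\le1.117\kappa\quad(k\ge3),\qquad\alpha_2\le2.793\kappa.$$
At least $3.48\kappa$ remains at $k=4$, and at least $2.11\kappa$ at $k=3$. It therefore suffices to prove $F_2>.925\kappa$.

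Write $H_2=u+iv$. We have
$$F_2\ge\frac{10}7-\frac r4-4u+\frac4S\Big|H_2-\frac17\Big|^2-2p|v|,\qquad u=\frac{P_2}n|H_2|^2.$$

In III, $4/S\ge1.27$ and $u\le.186|H_2|^2$. Hence
$$F_2\ge1.25+.458|H_2|^2-.637|H_2|>1.$$

In IV, $4/S\ge1.42$, $r\le.5$ and $2p|v|\le.18v^2+.362$. Hence
$$F_2\ge.97-4.406u+1.24|H_2|^2+.18u^2.$$
Lemma 8 gives $|H_2|^2\ge3u$. Also $u\le1$, because $(2\omega)^2\ge2\kappa\ge\kappa P_2$. Thus $F_2\ge.46>.925\kappa$.

### Conclusion

In every range, (16) forces $a_k=0$ for all $k\ge2$. Then $x(t)$ and $z(x(t))$ are both sinusoids, up to constants. They have the same extremum times, so $z$ is an affine function of $x$ on an interval. This contradicts the formula for $z$.

There is therefore no nonconstant periodic solution. By Proposition 5 and fact 3, every limit set contains zero. By fact 2, every solution converges to zero. Instability for $\tau>\tau_*$ gives the converse. This proves Theorem 1, and the case $c=0$ is Wright's conjecture. ∎

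## 8. Proof of Theorem 2

We construct a subcritical Hopf bifurcation. The analogous mechanism for Clark's difference equation was found in [JP].

For $\epsilon>0$ put
$$\varphi(x)=\int_0^xe^{-\epsilon u^2-u^4}du,\qquad f=\frac\varphi{1+\varphi}.$$
Since $|\varphi|<\Gamma(5/4)<1$, the function $f$ is bounded and analytic, with $f'>0$. Its Schwarzian equals that of $\varphi$. This is $v''-v'^2/2<0$, where $v=-\epsilon x^2-x^4$. Moreover,
$$w=x-f(x)=x^2-(1-\epsilon/3)x^3+O(x^4).$$

At $\tau=\tau_*$ the simple characteristic roots $\pm is$ cross the imaginary axis transversally. Hopf's theorem gives periodic solutions with $\hat x_1=\rho>0$ small. The equations $\Delta_k\hat x_k=\hat w_k$ for $k=0,2$ give
$$\hat x_0=2\rho^2/n+O(\rho^4),\qquad\hat x_2=\rho^2/\Delta_2+O(\rho^4).$$
At the bifurcation point, $\Delta_2=1+3c-2c^3-2is^3$. The equation for $k=1$ then gives $\Delta_1=C\rho^2+O(\rho^4)$, where
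$$C=\frac4n+\frac2{\Delta_2}-3+\epsilon=\frac{(1-c)(7-8c)}{n(5-4c)}+\epsilon+\frac{4is^3}{n^2(5-4c)}.$$
Linearizing $\Delta_1=1+(c+i\omega)e^{i\omega\tau}$ at $(s,\tau_*)$ yields
$$s(\tau-\tau_*)=\Big(\frac{\tau_*+c}s\operatorname{Re}C-\operatorname{Im}C\Big)\rho^2+O(\rho^4).$$
For $c\in[7/8,1)$ and small $\epsilon$, the coefficient is negative. These periodic solutions therefore exist at delays $\tau<\tau_*$, where zero is exponentially stable. ∎

Theorem 2 does not settle the negative Schwarzian conjecture at $c=0$. Nor do we prove a nonlinear version of the theorem of [BC] for arbitrary delay distributions.
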